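\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,sectsty}
\usepackage{palatino}

\def\mf#1{\mathfrak{#1}}
\def\mc#1{\mathcal{#1}}
\def\tx#1{\mathrm{#1}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\lmod{\backslash}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\sectionfont{\center\sc\normalsize}
\subsectionfont{\bf\normalsize}
\numberwithin{equation}{subsection}

\begin{document}

\begin{center}\large\sc
On ratios of critical values of Langlands--Shahidi $L$-functions over totally imaginary fields
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

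\begin{abstract}
Let $M$ be a maximal Levi subgroup of a connected reductive group $G$ over a totally imaginary number field, and let $\Pi$ be a cohomological cuspidal representation of $M$. The constant term of the associated Eisenstein series contains a ratio of $L$-values. We prove that, when these values are critical and the point of evaluation is not to the left of the unitary axis, the ratio is an algebraic multiple of a power of $2\pi i$ and obeys the reciprocity law predicted by Deligne's conjecture. We assume that $\Pi$ has regular weight, or that $M$ is a product of general linear groups. Neither genericity nor self-duality is required. This carries out Harder's program of rank one Eisenstein cohomology over such fields for groups of all types.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General discussion}

Let $F$ be a totally imaginary number field and $\mc{M}$ a pure motive over $F$ of rank $n$. Deligne's conjecture \cite{Del79} expresses each critical value of $L(s,\mc{M})$ in terms of a power of $2\pi i$ and one of two periods $c^\pm$, which alternate as $s$ runs through the critical integers. Since $F$ has no real place, the two periods agree up to a sign that can be read off from the Hodge numbers, see \cite{DR} and Remark \ref{rem:deligne}. The conjecture therefore has a consequence in which no period appears: if $m$ and $m+1$ are critical, then
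\[ \pm(2\pi i)^{n[F:\Q]/2}\,\frac{L(m,\mc{M})}{L(m+1,\mc{M})} \]
is algebraic and equivariant under $\tx{Aut}(\C)$. This assertion makes sense for the $L$-functions of a cohomological cuspidal representation, whether or not a motive is known to exist.

Ratios of this shape occur in the constant terms of Eisenstein series. Harder saw that this should make them visible in the rational structure of the cohomology of arithmetic groups. He treated Hecke characters in \cite{Har87}, and discussed general maximal parabolic subgroups in \cite{Har10}. The problem of proving such a theorem for all $L$-functions of the Langlands--Shahidi method has since been approached one family at a time. Over totally real fields there are the works of Harder--Raghuram \cite{HR20} on $\tx{GL}_n\times\tx{GL}_{n'}$ and of Bhagwat--Raghuram \cite{BR} on even orthogonal groups. Over totally imaginary fields, the closest results to ours are those of Raghuram \cite{Rag} for $\tx{GL}_n\times\tx{GL}_{n'}$ and of Hosseinijafari \cite{Hos} for the ambient group $G_2$. For conjugate self-dual representations over CM fields, some Rankin--Selberg and Asai values are also accessible through period integrals \cite{GL21}.

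Two of the steps have been studied in greater generality: the arithmetic of $p$-adic intertwining operators in \cite{Rag23}, and the combinatorics of Kostant representatives in \cite{Hos26}. To our knowledge there has been no general treatment of the archimedean intertwining operator on cohomology, and no theorem for general groups.

\subsection{Main results and methods}

This paper solves the problem for every connected reductive group $G$ over a totally imaginary field $F$. Let $P=MN$ be a maximal parabolic $F$-subgroup and let $r_1\oplus\dots\oplus r_h$ be the usual decomposition of the adjoint action of ${^LM}$ on $\tx{Lie}(\hat N)$. Let $\Pi$ be a cohomological cuspidal representation of $M(\A)$. We assume that its weight is regular, or that $M$ is a product of general linear groups; the weaker condition that is really used is Definition \ref{dfn:st}. Then $\Pi$ has a cuspidal conjugate ${^\sigma\Pi}$ for each $\sigma\in\tx{Aut}(\C)$.

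Identify each archimedean completion of $F$ with $\C$. Composing the archimedean parameters of $\Pi$ with $r_j$ gives altogether $d_j=\frac12[F:\Q]\dim r_j$ characters $z^p\bar z^{p'}$. They satisfy $p+p'=jw$ for a single number $w$. Let $\epsilon_j(\Pi)$ be the product of the signs of the numbers $p-p'$, and put
\[ \mc{Q}_j(s,\Pi)=\epsilon_j(\Pi)\,(2\pi i)^{d_j}\,\frac{L^S(s,\Pi,r_j)}{L^S(s+1,\Pi,r_j)}. \]
Let $m\geq -w/2$ be such that $jm$ and $jm+1$ are critical for $L(s,\Pi,r_j)$, for all $j$.
\begin{enumerate}
\item We prove that $\mc{Q}(s,\Pi)=\prod_j\mc{Q}_j(js,\Pi)$ is holomorphic at $s=m$, and that
\[ \sigma\big(\mc{Q}(m,\Pi)\big)=\mc{Q}(m,{^\sigma\Pi}),\qquad \sigma\in\tx{Aut}(\C). \]
In particular $\mc{Q}(m,\Pi)$ is algebraic. This is Theorem \ref{thm:main}.
\item When $h=1$ this concerns a single $L$-function, and covers all its consecutive critical values from the center rightwards. The examples include the twisted symmetric and exterior squares of $\tx{GL}_n$, the Asai $L$-functions for quadratic extensions of $F$, the twisted standard $L$-functions of $\tx{Sp}_{2n}$ and $\tx{SO}_{2n}$, the half-spin $L$-functions in type $D_5$, and the $L$-function of degree $27$ in type $E_6$.
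\item When $h>1$ and $G$ is split, we prove the same law for each $\mc{Q}_j(jm,\Pi)$ separately, provided those with $j\geq2$ are finite and non-zero. The examples include the exterior cubes of $\tx{GL}_6$, $\tx{GL}_7$, $\tx{GL}_8$, and the $L$-function of degree $56$ in type $E_7$.
\end{enumerate}
We do not treat fields with a real place, where relative periods intervene. We also make no assertion when the values of $r_1$ are critical but those of some other $r_j$ are not.

The archimedean part of the proof compares two normalizations, a viewpoint suggested by the work of Kaletha--Mezo and its appendix by Davis \cite{KM26}. For an automorphism fixing a generic discrete series representation, they compare two normalizations of the intertwining operator. One is analytic, by a Whittaker functional, and one is algebraic, by Lie algebra homology. The two differ by the action of the automorphism on a determinant line, formed from the non-compact roots of a Borel subalgebra that is stable under the Cartan involution. This action is a sign, although the theorem is far from formal.

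Our groups have no discrete series and our intertwining operator does not come from an automorphism, but our comparison has a similar shape. The criticality hypothesis says precisely that the infinitesimal character of the induced representation singles out a Borel subalgebra $\mf{t}+\mf{u}$ stable under the Cartan involution. The standard intertwining operator between the inductions from $P$ and from the opposite parabolic $P^-$ has an analytic normalization, by local $L$-factors. It also has an algebraic one, by Poincar\'e duality for the Lie algebra of $N$, which is defined over $\Q$. Both can be evaluated on the line $\det(\mf{u}/\mf{u}\cap\mf{k})$. Theorem \ref{thm:sign} shows that, apart from Galois invariant constants, they differ by the sign $\prod_j\epsilon_j(\Pi)$. The Galois group takes over the role of the group of automorphisms. For a split group over a CM field, the sign changes under $\sigma$ by the signature of a permutation of roots, as in \cite{KM26}.

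The global part has to do without strong multiplicity one, which in \cite{HR20} isolates $\Pi$ in the cohomology of the boundary. We use instead the decomposition by cuspidal support of Franke--Schwermer \cite{FS98}, in a way that does not require this decomposition to be rational. At the ramified places we use sections supported in the open Bruhat cell, so no local $L$-factors are needed there. This is why $\Pi$ need not be generic and $G$ need not be quasi-split.

\subsection{Outline of the material}

Section \ref{sec:arch} is purely archimedean. It introduces the determinant line and compares the two normalizations. Section \ref{sec:coh} collects what we need about automorphic cohomology and the action of $\tx{Aut}(\C)$ on it. Section \ref{sec:main} contains the statement and proof of the main theorem, followed by its consequences for individual $L$-functions. The appendix evaluates the integral on which Theorem \ref{thm:sign} rests.

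\subsection{Acknowledgements}

The plan of reading a ratio of $L$-values off the two boundary components of an Eisenstein class is Harder's. The reduction of the archimedean operator to $\tx{SL}_2(\C)$ is classical \cite{Duf75}, and is used for general linear groups in \cite{Rag}. The use of sections supported in the open cell goes back to Rallis.

\section{Two normalizations of an intertwining operator} \label{sec:arch}

Throughout the paper $F$ is a totally imaginary number field with ring of adeles $\A$, and $G$ is a connected reductive $F$-group. We fix a maximal proper parabolic $F$-subgroup $P=MN$, with opposite $P^-=MN^-$, and a maximal $F$-torus $T\subset M$. The letter $Q=MN_Q$ stands for either $P$ or $P^-$, and $\delta_Q$ for its modulus character.

\subsection{Roots and measures} \label{sub:roots}

We put $\mf{g}=\tx{Lie}(G)\otimes_\Q\C$, and similarly for subgroups. An algebraic representation of $G$ means a complex algebraic representation of $\tx{Res}_{F/\Q}G$. Let $X$ be the character lattice of $\tx{Res}_{F/\Q}T$. Let $R,R_M,R_N\subset X$ be the sets of roots in $\mf{g},\mf{m},\mf{n}$, and $\Omega\supset\Omega_M$ the Weyl groups of $R\supset R_M$. Write $\rho_Q$ for half the sum of the roots in $\mf{n}_Q$.

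The group $\tx{Aut}(\C)$ acts on $X$, preserving $R_M$ and $R_N$. A bar denotes the action of complex conjugation. Each root $\alpha$ belongs to an embedding $F\to\C$, and $\bar\alpha$ belongs to the conjugate embedding. Choose one embedding for each archimedean place, and let $\Phi_0\subset R_N$ consist of the roots belonging to the chosen embeddings. Then $\Phi_0$ is stable under $\Omega_M$ and $R_N=\Phi_0\sqcup\bar\Phi_0$. Put $d=|\Phi_0|$.

The group $G_\infty=G(F\otimes\R)$ is a connected complex group. Let $K$ be a maximal compact subgroup whose Cartan involution $\theta$ preserves $T_\infty$. Let $\mf{k}$ be its complexified Lie algebra and $K_M=K\cap M_\infty$. We have $\theta\alpha=-\bar\alpha$ for all $\alpha\in R$. The root homomorphisms $\tx{SL}_2(\C)\to G_\infty$ can be chosen to carry $\tx{SU}(2)$ into $K$. They then provide root vectors satisfying
\begin{equation} \label{eq:vectors}
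[X_\alpha,X_{-\alpha}]=\alpha^\vee,\qquad \overline{X_\alpha}=X_{\bar\alpha},\qquad \theta X_\alpha=-X_{-\bar\alpha}.
\end{equation}
Let $\kappa$ be the Killing form of $\mf{g}$. The number $\kappa_\alpha=\kappa(X_\alpha,X_{-\alpha})=\frac12\kappa(\alpha^\vee,\alpha^\vee)$ is rational and positive, and is unchanged when $\alpha$ is moved by $\Omega$ or by $\tx{Aut}(\C)$.

Fix a non-zero $\Q$-rational form $\omega\in\bigwedge^{2d}(\mf{n}^-)^*$ and put
\[ \omega_0=\omega\Big(\bigwedge_{\alpha\in\Phi_0}(X_{-\alpha}\wedge X_{-\bar\alpha})\Big). \]
Since $\bar\omega_0=(-1)^d\omega_0$, we may choose the sign of $\omega$ so that
\begin{equation} \label{eq:omega}
(-1)^{d(d-1)/2}\,\omega_0=i^{-d}\,|\omega_0|.
\end{equation}
We use the Haar measures defined by $\omega$ on the groups $N^-(F\otimes\Q_p)$, $p\leq\infty$. Their product gives $N^-(F)\lmod N^-(\A)$ volume $1$, and compact open subgroups of $N^-(\A_f)$ have rational volume. The measure on $N^-_\infty$ is $|\omega_0|\prod_{\alpha\in\Phi_0}|dx_\alpha\wedge d\bar x_\alpha|$, where $x_\alpha$ is the coordinate on the root subgroup $\{\exp(xX_{-\alpha}+\bar xX_{-\bar\alpha})\}$.

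\subsection{Critical parameters and the determinant line}

A character of the connected group $T_\infty$ is determined by its differential $\lambda\in\mf{t}^*$. Write $\lambda_\alpha=\<\lambda,\alpha^\vee\>$. Fix a Borel subgroup $B_M=T_\infty U_M$ of the complex group $M_\infty$, and let $\tau_\lambda$ be the representation of $M_\infty$ obtained from this character by normalized induction. It has infinitesimal character $\lambda$.

\begin{dfn}
We call $\lambda$ \emph{critical} if it is congruent modulo $X$ to half the sum of a system of positive roots of $R$, and $\lambda_\alpha\lambda_{\bar\alpha}<0$ for all $\alpha\in R$.
\end{dfn}

For the rest of this section $\lambda$ is critical. Let $\mf{u}$ be the sum of the root spaces with $\lambda_\alpha>0$. It is stable under $\theta$. The set
\[ \Phi=\{\alpha\in R_N\,|\,\lambda_\alpha>0\}=\{\alpha_1,\dots,\alpha_d\} \]
satisfies $R_N=\Phi\sqcup\bar\Phi$, and the roots in $\mf{u}\cap\mf{n}^-$ are the $-\bar\alpha_i$. Define
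\[ \epsilon(\lambda)=(-1)^{|\Phi_0\smallsetminus\Phi|},\qquad a(\lambda)=\prod_{\alpha\in\Phi}\frac{\kappa_\alpha}{\lambda_\alpha}\in\Q^\times, \]
\[ \xi_P=X_{\alpha_1}\wedge\dots\wedge X_{\alpha_d},\qquad \xi_{P^-}=X_{-\bar\alpha_1}\wedge\dots\wedge X_{-\bar\alpha_d}. \]
The space $\mf{u}\cap\tx{Lie}(U_M)_\C$ has dimension $q_M=|R_M|/4$. Let $\xi_M$ generate its top exterior power, and put $q=q_M+d$.

\begin{lem} \label{lem:line}
The vectors $\xi_M\wedge\xi_P$ and $\xi_M\wedge\xi_{P^-}$ have the same image $\xi$ in $\bigwedge^q(\mf{g}/\mf{k})$. This image generates the line $\det(\mf{u}/\mf{u}\cap\mf{k})$.
\end{lem}
\begin{proof}
The roots in $\mf{u}$ fall into $\theta$-orbits $\{\alpha,-\bar\alpha\}$ of size two. The roots in $\tx{Lie}(U_MN_\infty)_\C$ form a positive system stable under complex conjugation, so they contain exactly one member of each orbit. Hence the image of $\xi_M\wedge\xi_P$ generates the line. By \eqref{eq:vectors} the element $X_\alpha-X_{-\bar\alpha}=X_\alpha+\theta X_\alpha$ lies in $\mf{k}$, so the two images are equal.
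\end{proof}

\subsection{The cohomological normalization} \label{sub:cohnorm}

Let $\rho_\mf{u}$ be half the sum of the roots in $\mf{u}$. Let $E$ be the irreducible algebraic representation of $G$ whose dual $E^*$ has infinitesimal character $\lambda$, and let $e\in E^*$ be a highest weight vector for $\mf{u}$. Its weight is $\lambda-\rho_\mf{u}$. We need Kostant's theorem \cite[\S5]{Kos61} in the following form.

\begin{fct} \label{fct:kostant}
The $\mf{m}$-module $\bigwedge^\bullet\mf{n}_Q\otimes E^*$ has exactly one constituent with infinitesimal character $\lambda+\rho_Q$. It is the submodule $V_Q^*\subset\bigwedge^d\mf{n}_Q\otimes E^*$ generated by the $(\mf{u}\cap\mf{m})$-highest weight vector $\xi_Q\otimes e$.
\end{fct}

Its dual $V_Q$ is thus a canonical direct summand of the complex $\bigwedge^\bullet\mf{n}_Q^*\otimes E$, placed in degree $d$. The objects $E$ and $V_Q$ depend only on the orbit $\Omega_M\lambda$.

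Write $I_Q(\tau)$ for the normalized induction of a representation $\tau$ of $M_\infty$. A relative cochain with values in $I_Q(\tau)\otimes E$ is a $K$-map $c:\bigwedge^n(\mf{g}/\mf{k})\otimes E^*\to I_Q(\tau)$. Consider
\[ y\otimes z\otimes e'\mapsto c\big((y\wedge z)\otimes e'\big)(1),\qquad y\in{\textstyle\bigwedge^{n-d}}(\mf{m}/\mf{m}\cap\mf{k}),\ z\in{\textstyle\bigwedge^d}\mf{n}_Q,\ e'\in E^*. \]
Restricting the last two variables to $V_Q^*$ gives a cochain $D_Qc$ with values in $\tau\delta_Q^{1/2}\otimes V_Q$. Shapiro's lemma, Fact \ref{fct:kostant} and Wigner's lemma combine to give Delorme's lemma \cite[III.3.3]{BW00}.

\begin{fct} \label{fct:delorme}
If $\tau$ has generalized infinitesimal character $\lambda$, then $D_Q$ induces an isomorphism
\[ H^n(\mf{g},K;I_Q(\tau)\otimes E)\to H^{n-d}(\mf{m},K_M;\tau\delta_Q^{1/2}\otimes V_Q). \]
\end{fct}

For $\tau=\tau_\lambda$ the same lemma, applied to $B_M\subset M_\infty$, computes the right hand side. It vanishes in degrees below $q_M$. In degree $q_M$ it is a line $h_Q$, and the linear form
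\[ \ell_Q(c)=c(\xi_M\otimes\xi_Q\otimes e)(1) \]
is well defined and non-zero on $h_Q$.

Extend $\kappa$ by determinants to a perfect pairing of $\bigwedge^d\mf{n}$ with $\bigwedge^d\mf{n}^-$. Define an isomorphism $\beta:\bigwedge^d\mf{n}^-\to\bigwedge^d\mf{n}$ by
\[ \kappa(\beta(y),y')=\omega(y'\wedge y),\qquad y,y'\in{\textstyle\bigwedge^d}\mf{n}^-. \]
It is defined over $\Q$, does not depend on $\lambda$, and satisfies $\beta(gy)=\det(g|\mf{n})^{-1}g\beta(y)$ for $g$ in $\tx{Res}_{F/\Q}M$.

\begin{lem} \label{lem:beta}
We have $\beta(\xi_{P^-})=b\,\xi_P$, where $b=\epsilon(\lambda)\,i^{-d}\,|\omega_0|\prod_{\alpha\in\Phi}\kappa_\alpha^{-1}$.
\end{lem}
\begin{proof}
The only monomial $y'$ in the root vectors with $y'\wedge\xi_{P^-}\neq0$ is $y'=\bigwedge_iX_{-\alpha_i}$. So $\beta(\xi_{P^-})=b\,\xi_P$ with
\[ b\prod_{\alpha\in\Phi}\kappa_\alpha=\omega(y'\wedge\xi_{P^-})=(-1)^{d(d-1)/2}\,\omega\Big(\bigwedge_{\alpha\in\Phi}(X_{-\alpha}\wedge X_{-\bar\alpha})\Big). \]
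Passing from $\Phi$ to $\Phi_0$ reverses $|\Phi_0\smallsetminus\Phi|$ of the factors $X_{-\alpha}\wedge X_{-\bar\alpha}$. Now use \eqref{eq:omega}.
\end{proof}

It follows that $\beta\otimes1$ carries $V_{P^-}^*$ onto $V_P^*$. Its transpose is an isomorphism of algebraic representations
\[ \beta^*:V_P\otimes\det\mf{n}\to V_{P^-}. \]
Since $M_\infty$ is connected, it acts on $\det\mf{n}$ by $\delta_P$. Hence $\beta^*$ identifies $\delta_P^{1/2}\otimes V_P$ with $\delta_{P^-}^{1/2}\otimes V_{P^-}$, and gives an isomorphism $\beta^*:h_P\to h_{P^-}$.

\subsection{The sign} \label{sub:sign}

Let $J:I_P(\tau_\lambda)\to I_{P^-}(\tau_\lambda)$ be the standard intertwining operator, obtained by analytic continuation from $Jf(g)=\int_{N^-_\infty}f(ng)\,dn$.

\begin{thm} \label{thm:sign}
The operator $J$ is holomorphic at $\lambda$, and on $H^q(\mf{g},K;I_P(\tau_\lambda)\otimes E)$ we have
\[ D_{P^-}\circ J=\epsilon(\lambda)\,a(\lambda)\,(2\pi i)^d\cdot\beta^*\circ D_P. \]
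\end{thm}
\begin{proof}
Holomorphy is part of Proposition \ref{pro:integral}. By induction in stages we regard the elements of $I_Q(\tau_\lambda)$ as scalar functions on $G_\infty$. Let $c$ be a cocycle and put $f=c(\xi\otimes e)$. Lemmas \ref{lem:line} and \ref{lem:beta} give
\[ \ell_{P^-}(D_{P^-}Jc)=(Jf)(1),\qquad \ell_{P^-}(\beta^*D_Pc)=b\,f(1). \]
The algebra $\mf{u}\cap\mf{k}$ acts nilpotently on $\mf{u}/\mf{u}\cap\mf{k}$, so it kills $\xi$. It also kills $e$, and hence $f$. The weight of $(\xi_M\wedge\xi_P)\otimes e$ is $\lambda$ plus half the sum of the roots of $U_MN_\infty$, and this half sum vanishes on $\mf{t}\cap\mf{k}$. So $f$ has weight $\lambda|_{\mf{t}\cap\mf{k}}$. Proposition \ref{pro:integral} now yields
\[ (Jf)(1)=|\omega_0|\prod_{\alpha\in\Phi}\frac{2\pi}{\lambda_\alpha}\cdot f(1)=\epsilon(\lambda)\,a(\lambda)\,(2\pi i)^d\cdot b\,f(1). \]
Since $\ell_{P^-}$ is injective on $h_{P^-}$, the theorem follows.
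\end{proof}

The factor $\prod_\Phi2\pi/\lambda_\alpha$ is the ratio of archimedean $L$-factors by which $J$ is usually normalized. We will see that it is invariant under $\tx{Aut}(\C)$, whereas $\epsilon(\lambda)$ in general is not.

\section{Automorphic cohomology and automorphisms of $\C$} \label{sec:coh}

\subsection{Cuspidal support} \label{sub:support}

Let $H$ be $G$ or $M$, and let $K_H$ be $K$ or $K_M$. Let $A_H$ be the identity component of the real points of the maximal $\Q$-split central torus of $\tx{Res}_{F/\Q}H$, and $\mf{a}_H$ its real Lie algebra. An element $\zeta\in\mf{a}_{H,\C}^*$ defines a character $|\cdot|^\zeta$ of $H(F)\lmod H(\A)$.

An algebraic representation $V$ defines local systems on the spaces $H(F)\lmod H(\A)/K_HK_f$. We write $H^\bullet(Y_H,V)$ for the direct limit of their cohomology over the compact open subgroups $K_f\subset H(\A_f)$. Dividing by $A_H$ does not change this cohomology. For $\sigma\in\tx{Aut}(\C)$ put ${^\sigma V}=V\otimes_{\C,\sigma}\C$. The $\sigma$-linear map $V\to{^\sigma V}$ commutes with $H(F)$, so it induces a $\sigma$-linear $H(\A_f)$-equivariant bijection
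\[ \sigma:H^\bullet(Y_H,V)\to H^\bullet(Y_H,{^\sigma V}). \]

Let $\mc{A}(H)$ be the space of all automorphic forms, with no condition on the action of $A_H$. Franke's theorem \cite[Theorem 18]{Fra98} states that
\[ H^\bullet(Y_H,V)=H^\bullet(\mf{h},K_H;\mc{A}(H)\otimes V). \]
It is usually formulated modulo $A_H$. The two versions are equivalent by the Poincar\'e lemma for exponential polynomials on $\mf{a}_H$.

The space $\mc{A}(H)$ is a direct sum indexed by cuspidal supports, that is, by conjugacy classes of pairs consisting of a Levi subgroup and a cuspidal representation of it, not necessarily unitary. Normalized constant terms respect these decompositions. See \cite[III.3]{MW95} and \cite[\S1]{FS98}.

For a cuspidal representation $\Pi$ of $M(\A)$, let $\mc{C}_\Pi$ be the $\Pi$-isotypic space of cusp forms. The summand of $\mc{A}(M)$ indexed by $(M,\Pi)$ is $\mc{C}_\Pi\otimes\C[\mf{a}_M]$. We denote the corresponding summand of cohomology by $H^\bullet(Y_M,V)_\Pi$. By the K\"unneth formula, the map
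\begin{equation} \label{eq:bottom}
H^n(\mf{m},K_M;\mc{C}_\Pi\otimes V)\to H^n(Y_M,V)_\Pi
\end{equation}
is bijective in the lowest degree in which its source is non-zero.

\subsection{Conjugates of a cuspidal representation}

Call an automorphic representation $\Pi$ of $M(\A)$ \emph{discrete} if $\Pi\otimes|\cdot|^{-\nu}$ is unitary and square-integrable modulo $A_M$, for some $\nu\in\mf{a}_M^*$. Call it \emph{tempered at infinity} if moreover this twist has tempered archimedean component. Call it \emph{cohomological} for an irreducible algebraic representation $V$ if $H^\bullet(\mf{m},K_M;\Pi_\infty\otimes V)\neq0$.

The tempered representations of a complex group are the unitary principal series. So if $\Pi$ is tempered at infinity and cohomological for $V$, then $\Pi_\infty=\tau_\mu$, where $\mu\in\frac12X$ represents the infinitesimal character of $V^*$ and
\begin{equation} \label{eq:pure}
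\mu+\bar\mu=2\nu.
\end{equation}
Here $\nu$ is the character by which $\mf{a}_M$ acts on $V^*$. These conditions determine $\Pi_\infty$ in terms of $V$. Indeed, if $n\mu$ also satisfies \eqref{eq:pure} for some $n\in\Omega_M$, then $\bar n\bar\mu=n\bar\mu$. As $\mu$ is $M$-regular we get $\bar n=n$, so $n$ lies in the Weyl group of $M_\infty$.

\begin{dfn} \label{dfn:st}
Let $\Pi$ be cuspidal and cohomological for $V$. We call $\Pi$ \emph{Galois tempered} if, for each $\sigma\in\tx{Aut}(\C)$, every discrete representation that has finite part ${^\sigma\Pi_f}$ and is cohomological for ${^\sigma V}$ is tempered at infinity.
\end{dfn}

\begin{lem}
A cuspidal representation that is cohomological for $V$ is Galois tempered in each of the following cases.
\begin{enumerate}
\item The highest weight of $V$ is regular.
\item $M$ is a product of general linear groups over finite extensions of $F$.
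\end{enumerate}
\end{lem}
\begin{proof}
(1) The highest weight of ${^\sigma V}$ is regular too. In the classification of unitary cohomological representations \cite{VZ84}, a regular weight forces the $\theta$-stable parabolic subalgebra to be a Borel subalgebra. The representation is then tempered.

(2) By \cite[Th\'eor\`eme 3.13]{Clo90}, ${^\sigma\Pi_f}$ is the finite part of a cuspidal cohomological representation. It is tempered at infinity by \cite[Lemme 4.9]{Clo90}. By strong multiplicity one for the discrete spectrum it is the only discrete representation with this finite part.
\end{proof}

\begin{lem} \label{lem:conj}
Let $\Pi$ be Galois tempered. There is a unique cuspidal representation ${^\sigma\Pi}$ with finite part ${^\sigma\Pi_f}$ that is cohomological for ${^\sigma V}$. It is Galois tempered, and
\[ \sigma\big(H^\bullet(Y_M,V)_\Pi\big)\subset H^\bullet(Y_M,{^\sigma V})_{^\sigma\Pi}. \]
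The set of all ${^\sigma\Pi}$ is finite.
\end{lem}
\begin{proof}
Consider the inner cohomology, the image of the compactly supported cohomology of the quotient by $A_M$. It is compatible with $\sigma$. It contains the cuspidal cohomology, and is contained in the image of the cohomology of the sum of all discrete representations, see \cite[\S5]{Bor81} and \cite[\S3.5]{Clo90}. The latter cohomology is a semi-simple $M(\A_f)$-module.

The non-zero space $\sigma(H^\bullet(Y_M,V)_\Pi)$ is ${^\sigma\Pi_f}$-isotypic. It therefore lies in the image of the cohomology of the discrete representations with finite part ${^\sigma\Pi_f}$. Those that contribute are tempered at infinity by assumption, so they are all isomorphic. They consist of cusp forms, by Wallach's theorem \cite{Wal84} that a square-integrable automorphic representation with tempered archimedean component is cuspidal. This gives ${^\sigma\Pi}$ and the inclusion. The condition of Definition \ref{dfn:st} is the same for $\Pi$ and ${^\sigma\Pi}$. Finally, there are only finitely many ${^\sigma V}$, and cohomology at a fixed level is finite-dimensional.
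\end{proof}

We write $\Q(\Pi)$ for the number field fixed by the stabilizer of $\Pi$ in $\tx{Aut}(\C)$.

\subsection{Restriction to a parabolic subgroup}

Let $\lambda$ be critical, with $E$ and $V_Q$ as in \S\ref{sub:cohnorm}. Write $\tx{Ind}_Q$ for unnormalized smooth induction from $Q(\A_f)$ to $G(\A_f)$. By the theorems of Nomizu--van Est and Kostant, the cohomology of $Q(F)\lmod G(\A)/K$ with coefficients in $E$ is
\[ \bigoplus_k\tx{Ind}_Q\,H^{\bullet-k}\big(Y_M,H^k(\mf{n}_Q,E)\big). \]
Pulling back to this space and projecting to the summand $V_Q\subset H^d(\mf{n}_Q,E)$ defines
\[ \tx{res}_Q:H^q(Y_G,E)\to\tx{Ind}_Q\,H^{q_M}(Y_M,V_Q). \]
This is a component of the restriction to a face of the Borel--Serre boundary. We use two standard properties, see \cite[\S\S1--2]{Sch83}, \cite{GHM94}, and \cite[Chapter 4]{HR20}.

\begin{fct} \label{fct:res}
\begin{enumerate}
\item The above description is rational. Thus $\sigma\circ\tx{res}_Q=\tx{res}_Q\circ\sigma$, where the map on the right is formed with ${^\sigma E}$ and ${^\sigma V_Q}$.
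\item On cocycles with values in automorphic forms, $\tx{res}_Q$ is the constant term along $Q$ followed by $D_Q$.
\end{enumerate}
\end{fct}

The automorphic form $\delta_P^{-1}$ defines a class in $H^0(Y_M,\det\mf{n})$. As a section of the local system it is the function $\delta_P^{-1}|_{M(\A_f)}$, which has rational values. Cup product with this class, followed by $\beta^*$, is an isomorphism
\begin{equation} \label{eq:iota}
\iota:H^{q_M}(Y_M,V_P)\to H^{q_M}(Y_M,V_{P^-}).
\end{equation}
Since $\beta$ is defined over $\Q$, we have $\sigma\circ\iota=\iota\circ\sigma$.

\section{Ratios of critical values} \label{sec:main}

\subsection{Statement of main result}

The simple roots of $G$ outside $M$ form one Galois orbit, so $\rho_P$ takes the same value $\varrho$ on their coroots. The \emph{level} of $\alpha\in R$ is the integer $j(\alpha)=\<\rho_P,\alpha^\vee\>/\varrho$. On $R_N$ it takes the values $1,\dots,h$. Let $r_j$ be the representation of ${^LM}$ on the part of $\tx{Lie}(\hat N)$ of level $j$, and $d_j=\frac12[F:\Q]\dim r_j$. Then $\sum_jd_j=d$. We normalize Satake parameters so that twisting by $\delta_P^{t/2}$ replaces $s$ by $s+j\varrho t$ in the $L$-function of $r_j$.

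Let $\Pi$ be Galois tempered, with $\Pi_\infty=\tau_\mu$. By \eqref{eq:pure} there is a number $w$ with $\mu_\alpha+\mu_{\bar\alpha}=j(\alpha)w$ for all $\alpha$. The archimedean factor of $L(s,\Pi,r_j)$ is
\[ L_\infty(s,\Pi,r_j)=\prod_{\alpha\in\Phi_0,\ j(\alpha)=j}\Gamma_\C\big(s+\max(\mu_\alpha,\mu_{\bar\alpha})\big). \]
A number $m\in\frac12\Z$ is \emph{critical} for $r_j$ if $m+\mu_\alpha\in\Z$ for the roots $\alpha$ of level $j$, and neither $L_\infty(s,\Pi,r_j)$ nor $L_\infty(1-s,\Pi,r_j^\vee)$ has a pole at $m$. The second condition reads $1-\max(\mu_\alpha,\mu_{\bar\alpha})\leq m\leq-\min(\mu_\alpha,\mu_{\bar\alpha})$. So $m$ and $m+1$ are both critical exactly when
\begin{equation} \label{eq:crit}
m+\mu_\alpha\in\Z\quad\text{and}\quad(m+\mu_\alpha)(m+\mu_{\bar\alpha})<0\qquad\text{whenever }j(\alpha)=j.
\end{equation}
In that case let $\epsilon_j(\Pi)$ be the product of the signs of $\mu_\alpha-\mu_{\bar\alpha}$ over the roots $\alpha\in\Phi_0$ of level $j$.

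Let $S$ be a finite set of places, containing the archimedean ones. We require that $G$, $P$, $M$ extend over the $S$-integers to a reductive group scheme, a parabolic subgroup and a Levi subgroup, and that $\Pi$ has a non-zero vector fixed by $M(\hat{\mc{O}}^S)$, where $\hat{\mc{O}}^S=\prod_{v\notin S}\mc{O}_v$. The partial $L$-functions $L^S(s,\Pi,r_j)$ are meromorphic \cite{Lan71}, \cite{Sha10}. Put
\[ \mc{Q}_j(s,\Pi)=\epsilon_j(\Pi)\,(2\pi i)^{d_j}\,\frac{L^S(s,\Pi,r_j)}{L^S(s+1,\Pi,r_j)},\qquad \mc{Q}(s,\Pi)=\prod_{j=1}^h\mc{Q}_j(js,\Pi). \]

\begin{thm} \label{thm:main}
Let $\Pi$ be Galois tempered. Let $m\geq-w/2$, and assume that $jm$ and $jm+1$ are critical for $r_j$, for $1\leq j\leq h$. Then the same hypotheses hold for every ${^\sigma\Pi}$, the function $\mc{Q}(s,\Pi)$ is holomorphic at $s=m$, and
\[ \sigma\big(\mc{Q}(m,\Pi)\big)=\mc{Q}(m,{^\sigma\Pi}),\qquad\sigma\in\tx{Aut}(\C). \]
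In particular $\mc{Q}(m,\Pi)\in\Q(\Pi)$.
\end{thm}

\begin{rem} \label{rem:deligne}
The sign is the one that Deligne's conjecture predicts. Let $\mc{M}$ be a motive over $F$ with no Hodge type $(p,p)$. The Betti realization of its restriction of scalars is a sum over the embeddings of $F$. The involution that is $+1$ on the summands for the chosen embeddings and $-1$ on the others is rational, preserves the Hodge filtration, and exchanges the two eigenspaces of complex conjugation. So $c^+/c^-$ is represented by its determinant on the middle step of the Hodge filtration. Up to a sign depending only on the rank, this is the product of the signs of $p-p'$. We will not use this remark.
\end{rem}

\subsection{Reduction to a critical parameter} \label{sub:red}

We first arrange that $M$ has an $F$-rational character $\varpi$ with $\<\varpi,\alpha^\vee\>=j(\alpha)$ for all $\alpha$. Such a character $\varpi_1$ exists for the group $G_1=G_\tx{sc}\times Z(G)^\circ$, namely a sum of fundamental weights. Let $C$ be the kernel of $G_1\to G$, and let $\tilde G$ be the quotient of $G_1\times\mathbb{G}_m$ by $\{(z,\varpi_1(z)^{-1})\,|\,z\in C\}$. Then $\tilde G$ is a central extension of $G$ by $\mathbb{G}_m$, and $(g,t)\mapsto\varpi_1(g)t$ descends to the preimage $\tilde M$ of $M$. The construction works over the $S$-integers.

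By Hilbert's Theorem 90, $\Pi$ pulls back to a cuspidal cohomological representation of $\tilde M(\A)$ with the same $L$-functions. It is again Galois tempered, because the discrete representations occurring in Definition \ref{dfn:st} are trivial on the central subgroup $\A^\times$. We may therefore replace $G$ by $\tilde G$.

Apply \eqref{eq:crit} to a simple root outside $M$. Modulo $X$, the element $\mu$ is half the sum of the positive roots of $R_M$, and this half sum takes the value $1-\varrho$ on the corresponding coroot. Since $2\varrho\in\Z$, the number $k=m+\varrho$ is an integer. Replace $\Pi$ by $\Pi\otimes|\varpi|^k$ and $m$ by $m-k$. This operation commutes with conjugation by $\sigma$, and affects neither the hypotheses nor the conclusion. We may thus assume $m=-\varrho$.

Now put $\tau=\Pi\otimes\delta_P^{-1/2}$ and $\lambda=\mu-\rho_P$. Then $\tau_\infty=\tau_\lambda$ and
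\begin{equation} \label{eq:shift}
\lambda_\alpha=j(\alpha)m+\mu_\alpha,\qquad L^S(s,\tau,r_j)=L^S(s+jm,\Pi,r_j),
\end{equation}
\begin{equation} \label{eq:exp}
\lambda_\alpha+\lambda_{\bar\alpha}=j(\alpha)(2m+w).
\end{equation}

\begin{lem} \label{lem:param}
\begin{enumerate}
\item The parameter $\lambda$ is critical, $V_P\cong V$, and $\epsilon(\lambda)=\prod_j\epsilon_j(\Pi)$.
\item The hypotheses of Theorem \ref{thm:main} hold for ${^\sigma\Pi}$. If $\lambda'$ is the parameter obtained from ${^\sigma\Pi}$, then $a(\lambda')=a(\lambda)$, and the representations attached to $\lambda'$ in \S\ref{sub:cohnorm} are ${^\sigma E}$ and ${^\sigma V_Q}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The congruence modulo $X$ follows from the one for $\mu$. For $\alpha\in R_N$ the inequality $\lambda_\alpha\lambda_{\bar\alpha}<0$ is \eqref{eq:crit} at the point $j(\alpha)m$. For $\alpha\in R_M$ we have $\lambda_{\bar\alpha}=-\lambda_\alpha$ by \eqref{eq:exp}, and $\lambda_\alpha\neq0$ since $\mu$ is $M$-regular. Both $V^*$ and $V_P^*$ have infinitesimal character $\lambda+\rho_P$. Finally, $\lambda_\alpha$ has the sign of $\lambda_\alpha-\lambda_{\bar\alpha}=\mu_\alpha-\mu_{\bar\alpha}$.

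(2) We have $\lambda'\in\Omega_M\cdot\sigma\lambda$, which gives the last assertion. The number $w$ depends only on the action of $\mf{a}_M$ on $V$, so it is the same for ${^\sigma V}$. Both $\Omega_M$ and $\sigma$ permute $R_N$ and preserve $j(\alpha)$ and $\kappa_\alpha$. Hence the multiset
\[ \{(j(\alpha),\kappa_\alpha,\lambda_\alpha)\,|\,\alpha\in R_N\} \]
is the same for $\lambda$ and $\lambda'$. This multiset determines $a(\lambda)$. By \eqref{eq:shift} and \eqref{eq:exp} it also determines whether the criticality hypothesis holds.
\end{proof}

\subsection{Eisenstein series}

We now use $I_Q$ also for normalized induction from $Q(\A)$ to $G(\A)$. For $f\in I_P(\mc{C}_\tau)$ and $\zeta\in\mf{a}_{M,\C}^*$, let $f_\zeta\in I_P(\mc{C}_\tau\otimes|\cdot|^\zeta)$ be the flat section through $f$, and $\tx{Eis}(f,\zeta)$ its Eisenstein series. Let $\mc{J}(\zeta)$ be the global intertwining operator to $I_{P^-}(\mc{C}_\tau\otimes|\cdot|^\zeta)$. By \cite[II.1.7]{MW95} the constant terms are
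\begin{equation} \label{eq:ct}
\tx{Eis}(f,\zeta)_P=f_\zeta+(\cdots),\qquad \tx{Eis}(f,\zeta)_{P^-}=\mc{J}(\zeta)f_\zeta+(\cdots).
\end{equation}
The terms $(\cdots)$ occur only when $P$ and $P^-$ are conjugate. After normalization they take values in automorphic forms on $M$ with infinitesimal character $n(\lambda+\zeta)$, for an element $n\in\Omega\smallsetminus\Omega_M$. Because $\lambda$ is regular for $G$, we have
\begin{equation} \label{eq:sep}
n\lambda\notin\Omega_M\lambda.
\end{equation}

\begin{lem} \label{lem:hol}
Both $\tx{Eis}(f,\zeta)$ and $\mc{J}(\zeta)f_\zeta$ are holomorphic at $\zeta=0$.
\end{lem}
\begin{proof}
If $2m+w=0$, then by \eqref{eq:exp} the representation $\tau$ is unitary up to a character of $G(\A)$, and we apply \cite[IV.1.11]{MW95}.

If $2m+w>0$, the real exponent of $\tau$ lies in the positive chamber for $P$. A pole of the Eisenstein series there is simple, and the residue is square-integrable up to a character of $G(\A)$, see \cite[IV.1.11, IV.3.11]{MW95}. A non-zero residue would thus generate a unitary module for the derived group of $G_\infty$ with infinitesimal character $\lambda$. A unitary module has the same infinitesimal character as its Hermitian dual, so $\lambda$ and $-\bar\lambda$ would be $\Omega$-conjugate on the span of the coroots. Since $\lambda$ is critical, both are dominant for $\mf{u}$. They would therefore agree on all coroots, which contradicts \eqref{eq:exp}.

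The assertion about $\mc{J}$ follows from \eqref{eq:ct} and \eqref{eq:sep}.
\end{proof}

Let $\mc{A}(G)_\tau$ be the summand of $\mc{A}(G)$ indexed by $(M,\tau)$, and $H^q(Y_G,E)_\tau$ the corresponding summand of cohomology. Define
\[ \mc{H}_Q=H^{q_M}(Y_M,V_Q)_{\tau\delta_Q^{1/2}}. \]
Write $\mc{C}_\tau=\tau_\lambda\otimes\mc{C}_f$, with $\mc{C}_f$ a multiple of $\tau_f$. By \eqref{eq:bottom} we have $\mc{H}_Q=h_Q\otimes\mc{C}_f\delta_Q^{1/2}$. The map \eqref{eq:iota} restricts to the bijection $\beta^*\otimes1:\mc{H}_P\to\mc{H}_{P^-}$.

\begin{pro} \label{pro:eis}
The map $\tx{res}_P$ is an isomorphism $H^q(Y_G,E)_\tau\to\tx{Ind}_P\,\mc{H}_P$. Each class in its source is $\tx{Eis}(c,0)$ for a unique $c\in H^q(\mf{g},K;I_P(\mc{C}_\tau)\otimes E)$, and
\[ \tx{res}_P\,\tx{Eis}(c,0)=D_Pc,\qquad \tx{res}_{P^-}\tx{Eis}(c,0)=D_{P^-}\mc{J}(0)c. \]
\end{pro}
\begin{proof}
The real exponent of $\tau$ lies in the closed positive chamber. In this situation the theorem of Franke--Schwermer \cite[Theorem 1.4]{FS98} says that $\mc{A}(G)_\tau$ is spanned by the Laurent coefficients at $\zeta=0$ of the series $\tx{Eis}(f,\zeta)$. (When $2m+w=0$ one could also start from $P^-$. The functional equation shows that the span is the same.) By Lemma \ref{lem:hol} these are Taylor coefficients. The Taylor coefficients of the $f_\zeta$ span $I_P(\mc{C}_\tau\otimes\C[\mf{a}_M])$, and we obtain an equivariant surjection
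\[ I_P(\mc{C}_\tau\otimes\C[\mf{a}_M])\to\mc{A}(G)_\tau. \]
By \eqref{eq:ct} and \eqref{eq:sep} it has a left inverse, namely the part of the normalized constant term along $P$ with generalized infinitesimal character $\lambda$. So it is an isomorphism.

Fact \ref{fct:delorme} and \eqref{eq:bottom} show that the inclusion of $I_P(\mc{C}_\tau)$ into $I_P(\mc{C}_\tau\otimes\C[\mf{a}_M])$ is an isomorphism on cohomology in degree $q$, and that $D_P$ identifies this cohomology with $\tx{Ind}_P\,\mc{H}_P$. The two formulas follow from Fact \ref{fct:res}(2) and \eqref{eq:ct}, because by \eqref{eq:sep} and Wigner's lemma the terms $(\cdots)$ have no cohomology with coefficients in $V_Q$.
\end{proof}

\subsection{The two restrictions of a class}

Fix a compact open subgroup $N_0\subset\prod_{v\in S,\,v\nmid\infty}N^-(F_v)$, and let $\tx{vol}\in\Q^\times$ be the volume of $N_0\times N^-(\hat{\mc{O}}^S)$. Let $x$ be a vector fixed by $M(\hat{\mc{O}}^S)$ in a smooth representation of $M(\A_f)$. Define an element $\phi_x$ of the unnormalized induction from $P(\A_f)$ by
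\[ \phi_x(pnk)=p\cdot x,\qquad p\in P(\A_f),\ n\in N_0,\ k\in G(\hat{\mc{O}}^S), \]
and by zero outside this set.

\begin{pro} \label{pro:two}
Let $x\in\mc{H}_P$ be fixed by $M(\hat{\mc{O}}^S)$.
\begin{enumerate}
\item The function $\mc{Q}(s,\Pi)$ is holomorphic at $s=m$.
\item There is a class $u\in H^q(Y_G,E)$ with
\begin{equation} \label{eq:u}
\tx{res}_P\,u=\phi_x,\qquad \tx{res}_{P^-}u\in\tx{Ind}_{P^-}\mc{H}_{P^-}.
\end{equation}
\item Every class $u\in H^q(Y_G,E)$ satisfying \eqref{eq:u} satisfies
\[ (\tx{res}_{P^-}u)(1)=\tx{vol}\cdot a(\lambda)\cdot\mc{Q}(m,\Pi)\cdot\iota(x). \]
\end{enumerate}
\end{pro}
\begin{proof}
(1) Let $y\in\mc{C}_f\delta_P^{1/2}$ be fixed by $M(\hat{\mc{O}}^S)$, and let $f_\infty\in I_P(\tau_\lambda)$. Deform $f_\infty\otimes\phi_y$ to an entire section $f_t$ of $I_P(\mc{C}_\tau\otimes|\varpi|^t)$, by using the flat section $f_{\infty,t}$ and the formula for $\phi_y$ for each $t$. We evaluate the intertwining integral at $g\in G_\infty$, for $\tx{Re}(t)$ large. At the finite places of $S$ the integrand is $y$ times the characteristic function of $N_0$. Outside $S$ we use the Gindikin--Karpelevich formula \cite{Lan71}, \cite[Chapter 4]{Sha10}. The result is
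\[ (\mc{J}(t\varpi)f_t)(g)=\tx{vol}\cdot\gamma(t)\cdot(Jf_{\infty,t})(g)\otimes y,\qquad \gamma(t)=\prod_{j=1}^h\frac{L^S(jt,\tau,r_j)}{L^S(jt+1,\tau,r_j)}. \]
This identity continues meromorphically. Its left hand side is holomorphic at $t=0$ by Lemma \ref{lem:hol}. By Theorem \ref{thm:sign} the operator $J$ is holomorphic and non-zero there. So $\gamma$ is holomorphic at $0$. By \eqref{eq:shift} and Lemma \ref{lem:param}(1),
\begin{equation} \label{eq:gamma}
\mc{Q}(m+t,\Pi)=\epsilon(\lambda)\,(2\pi i)^d\,\gamma(t).
\end{equation}

(2) Write $x=D_Pc_\infty\otimes y$ with $c_\infty\in H^q(\mf{g},K;I_P(\tau_\lambda)\otimes E)$. By Proposition \ref{pro:eis}, the class $u_x=\tx{Eis}(c_\infty\otimes\phi_y,0)$ satisfies \eqref{eq:u}.

(3) Write $u=u_\tau+u'$, where $u_\tau\in H^q(Y_G,E)_\tau$ and $u'$ belongs to the other cuspidal supports. The constant terms of a cocycle representing $u'$ have no component in the summand of $\mc{A}(M)$ indexed by $(M,\tau\delta_Q^{1/2})$. So $\tx{res}_Q\,u'$ takes values in the sum of the summands of $H^{q_M}(Y_M,V_Q)$ other than $\mc{H}_Q$. But $\tx{res}_Q\,u$ and $\tx{res}_Q\,u_\tau$ both take values in $\mc{H}_Q$. Hence $\tx{res}_Q\,u'=0$ for both choices of $Q$.

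Proposition \ref{pro:eis} now gives $u_\tau=u_x$. With the computation in (1) we find
\[ (\tx{res}_{P^-}u)(1)=\tx{vol}\cdot\gamma(0)\cdot D_{P^-}Jc_\infty\otimes y. \]
By Theorem \ref{thm:sign} this equals $\tx{vol}\cdot\gamma(0)\,\epsilon(\lambda)\,a(\lambda)\,(2\pi i)^d\cdot\iota(x)$, and we conclude by \eqref{eq:gamma}.
\end{proof}

\subsection{Completion of proof}

The first two assertions of Theorem \ref{thm:main} are Lemma \ref{lem:param}(2) and Proposition \ref{pro:two}(1). Choose a non-zero $x\in\mc{H}_P$ fixed by $M(\hat{\mc{O}}^S)$, and a class $u$ satisfying \eqref{eq:u}. Let $\sigma\in\tx{Aut}(\C)$, and write $\lambda'$ and $\mc{H}_Q'$ for the objects attached to ${^\sigma\Pi}$.

Since $\mc{H}_P=H^{q_M}(Y_M,V)_\Pi$, Lemma \ref{lem:conj} gives $\sigma\mc{H}_P\subset\mc{H}_P'$. Applying $\iota$ gives $\sigma\mc{H}_{P^-}\subset\mc{H}'_{P^-}$. Clearly $\sigma\phi_x=\phi_{\sigma x}$. By Fact \ref{fct:res}(1), the class $\sigma u$ therefore satisfies \eqref{eq:u} with respect to ${^\sigma\Pi}$ and $\sigma x$.

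We do not need to know the cuspidal support of $\sigma u$, since Proposition \ref{pro:two}(3) applies to every class satisfying \eqref{eq:u}. We can thus compute $(\tx{res}_{P^-}\sigma u)(1)$ from that proposition for ${^\sigma\Pi}$, or by applying $\sigma$ to its formula for $\Pi$. This gives
\[ \tx{vol}\cdot a(\lambda')\cdot\mc{Q}(m,{^\sigma\Pi})\cdot\iota(\sigma x)=\tx{vol}\cdot a(\lambda)\cdot\sigma\big(\mc{Q}(m,\Pi)\big)\cdot\iota(\sigma x). \]
We have $a(\lambda')=a(\lambda)$ by Lemma \ref{lem:param}(2), and $\iota(\sigma x)\neq0$. Theorem \ref{thm:main} is proved. \qed

\begin{rem}
Suppose that $F$ is a CM field, of discriminant $d_F$, and that $G$ and $T$ are split. Then $\sigma$ commutes with complex conjugation on $R_N$, so it permutes the pairs $\{\alpha,\bar\alpha\}$. The parity of the number of pairs whose orientation it reverses is the parity of $\sigma$ as a permutation of $R_N$. Hence
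\[ \epsilon(\lambda')/\epsilon(\lambda)=\tx{sgn}(\sigma\,|\,R_N)=\big(\sigma(\sqrt{d_F})/\sqrt{d_F}\big)^{\dim N}. \]
In this case Theorem \ref{thm:main} remains true when the factor $\epsilon(\lambda)(2\pi i)^d$ in $\mc{Q}$ is replaced by $|d_F|^{\frac12\dim N}(2\pi)^d$.
\end{rem}

\subsection{Individual $L$-functions}

We have $h=1$ exactly when $\hat N$ is abelian. Theorem \ref{thm:main} then applies to all consecutive critical points $m,m+1$ of $L(s,\Pi,r_1)$ whose midpoint is at least $(1-w)/2$, the center of the functional equation. The principal examples are the following, where $F'/F$ is a quadratic extension.
\[ \begin{array}{lll}
G&M&r_1\\ \hline
\tx{GL}_{n+n'}&\tx{GL}_n\times\tx{GL}_{n'}&\text{Rankin--Selberg}\\
\tx{GSpin}_{2n+1}&\tx{GL}_n\times\tx{GL}_1&\text{twisted symmetric square}\\
\tx{GSpin}_{2n}&\tx{GL}_n\times\tx{GL}_1&\text{twisted exterior square}\\
\tx{U}(n,n)&\tx{Res}_{F'/F}\tx{GL}_n&\text{Asai}\\
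\tx{Sp}_{2n+2}&\tx{GL}_1\times\tx{Sp}_{2n}&\text{twisted standard}\\
\tx{SO}_{2n+2}&\tx{GL}_1\times\tx{SO}_{2n}&\text{twisted standard}\\
E_6&\text{type }D_5&\text{half-spin, of degree }16\\
E_7&\text{type }E_6&\text{minuscule, of degree }27
\end{array} \]
In the first four rows every cuspidal cohomological $\Pi$ is allowed. The first row is the setting of \cite{Rag}.

When $h>1$ the factors can be separated by the induction of Langlands and Shahidi. For split groups we use the Chevalley models in the definition of $S$.

\begin{cor}
In the setting of Theorem \ref{thm:main}, assume that $G$ is split, and that $\mc{Q}_j(s,\Pi)$ is holomorphic and non-zero at $s=jm$ for $2\leq j\leq h$. Then for $1\leq j\leq h$ and all $\sigma$, the function $\mc{Q}_j(s,{^\sigma\Pi})$ is holomorphic at $s=jm$, and
\[ \sigma\big(\mc{Q}_j(jm,\Pi)\big)=\mc{Q}_j(jm,{^\sigma\Pi}). \]
\end{cor}
The additional hypothesis holds, for example, when the Euler products for $j\geq2$ converge absolutely at $jm$.
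\begin{proof}
Take $T$ split. The coroots of $G$ whose level is divisible by $j$ form a closed subsystem. Together with the corresponding roots they define a split group $G_j$ with maximal torus $T$. The roots of non-negative level define a maximal parabolic subgroup of $G_j$ with Levi factor $M$, and its representations are $r_j,r_{2j},\dots$. Theorem \ref{thm:main} applies to $G_j$ at the point $jm$. It shows that $\prod_{l\geq1}\mc{Q}_{lj}(ls,{^\sigma\Pi})$ is holomorphic at $s=jm$, with a value that is equivariant in $\sigma$.

We argue by descending induction on $j$. The factors with $l\geq2$ are holomorphic and equivariant by induction. They are non-zero for $\Pi$, hence for all ${^\sigma\Pi}$. Dividing by them gives the assertion for $j$.
\end{proof}

\begin{rem}
Let $G$ be split with $M$ of type $A$. The regularity assumption on the weight can then be avoided by changing $G$ without changing its adjoint group. Let $M_0$ be a product of general linear groups with the same root system as $M$. Let $r$ be an irreducible representation of $\hat M_0$ that agrees with $r_1$ on the derived Lie algebra, and let $\eta$ be its lowest weight. Choose a character $\chi$ of the diagonal torus of $M_0$ whose pairings with the simple coroots of $M_0$ are those of the simple root of $G$ outside $M$. Adjoin to the based root datum of $M_0\times\tx{GL}_1$ the simple coroot $(\eta,1)$ and the simple root $(\chi,2-\<\chi,\eta\>)$. The Cartan matrix is that of $G$, so we obtain a group with maximal Levi subgroup $M_0\times\tx{GL}_1$ and $r_1=r\otimes\tx{std}$. Thus, for instance, the twisted exterior cubes of $\tx{GL}_6$, $\tx{GL}_7$ and $\tx{GL}_8$ are covered without any regularity assumption.
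\end{rem}

Finally, the theorem gives a form of Deligne's prediction that vanishing at a critical point is invariant under $\tx{Aut}(\C)$. For Rankin--Selberg $L$-functions this goes back to M{\oe}glin \cite{Moe94}.

\begin{cor}
Assume that $h=1$, that $\Pi$ is Galois tempered, and that the center $m=(1-w)/2$ and the point $m+1$ are critical. Assume that $L^S(s,\Pi,r_1)$ and $L^S(s,{^\sigma\Pi},r_1)$ are holomorphic and non-zero at $m+1$. Then both are holomorphic at $m$, and one vanishes there if and only if the other does. \qed
\end{cor}

\appendix

\section{The integral in the proof of Theorem \ref{thm:sign}}

\subsection{Statement}

We keep the notation of \S\ref{sec:arch}, and identify $I_Q(\tau_\lambda)$ with the principal series induced from the Borel subgroup $B_MN_{Q,\infty}$. The calculation is classical, see \cite{Duf75}. We include it because the exact constant matters.

\begin{pro} \label{pro:integral}
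Let $\lambda$ be critical. Then $J$ is holomorphic at $\lambda$. If a $K$-finite $f\in I_P(\tau_\lambda)$ is killed by $\mf{u}\cap\mf{k}$ and has weight $\lambda|_{\mf{t}\cap\mf{k}}$, then
\[ (Jf)(1)=|\omega_0|\prod_{\alpha\in\Phi}\frac{2\pi}{\lambda_\alpha}\cdot f(1). \]
\end{pro}

\subsection{The case of rank one} \label{sub:rk1}

Consider the principal series of $\tx{SL}_2(\C)$ for the character $\tx{diag}(z,z^{-1})\mapsto z^p\bar z^{p'}$. Assume that $p-p'$ is a non-negative integer; the other case follows by complex conjugation. As functions of the bottom row, the vectors are the smooth functions on $\C^2\smallsetminus\{0\}$ with
\[ f(tx,ty)=t^{-p-1}\bar t^{-p'-1}f(x,y). \]
The value at the identity is $f(0,1)$, and that of the intertwining integral is $\int_\C f(x,1)\,|dx\wedge d\bar x|$. The substitution $x=1/y$ turns the part $|x|\geq1$ of the integral into
\[ \int_{|y|\leq1}y^p\bar y^{p'}f(1,y)\,\frac{|dy\wedge d\bar y|}{y\bar y}. \]
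By Taylor expansion of $f(1,y)$, this continues meromorphically in $p$, for fixed $p-p'$, with poles only at integers $p\leq0$.

The $\tx{SU}(2)$-type of dimension $p-p'+1$ occurs once. Its vectors of weight $p-p'$ are the multiples of
\[ f_0(x,y)=\bar y^{\,p-p'}(x\bar x+y\bar y)^{-p-1}. \]
We have $f_0(0,1)=1$ and
\[ \int_\C f_0(x,1)\,|dx\wedge d\bar x|=2\pi\int_0^\infty(1+t)^{-p-1}\,dt=\frac{2\pi}{p}. \]

\subsection{The general case}

Join $B_MN_\infty$ to $B_MN_\infty^-$ by a minimal gallery of Borel subgroups of $G_\infty$ containing $T_\infty$. It crosses once each of the $d$ walls given by the pairs $\{\alpha,\bar\alpha\}$ with $\alpha\in\Phi$. By the description of the measure in \S\ref{sub:roots}, the operator $J$ is $|\omega_0|$ times the composite of the corresponding rank one operators. After restriction along the root homomorphism, the operator for $\alpha$ is that of \S\ref{sub:rk1} with $(p,p')=(\lambda_\alpha,\lambda_{\bar\alpha})$. As $\lambda_\alpha>0>\lambda_{\bar\alpha}$, each factor is holomorphic at $\lambda$.

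The algebra $(\mf{t}+\mf{u})\cap\mf{k}$ is a Borel subalgebra of $\mf{k}$, and $f$ is a highest weight vector for it, or zero. So is the image of $f$ at each step of the gallery. For the subgroup $\tx{SU}(2)$ attached to $\alpha$, such a vector is extremal of weight $p-p'$. Its restriction to $\tx{SL}_2(\C)$ is therefore $f_0$ multiplied by its value at $1$. Hence the step for $\alpha$ multiplies the value at $1$ by $2\pi/\lambda_\alpha$. This proves Proposition \ref{pro:integral}. \qed

\end{document}
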